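\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}
\newcommand{\bt}{\mathbf t}\newcommand{\ba}{\mathbf a}\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sub-convexity for $GL(n)\times GL(2)$]{Sub-convexity bound for
$GL(n)\times GL(2)$ $L$-functions: Almost all hybrid level ranges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a $GL(n)$ cusp form of arbitrary level $P$, and let $f$ be a $GL(2)$ newform of prime level $q\nmid P$ with trivial nebentypus. For every $n$ we prove a subconvex bound for $L(1/2,\pi\times f)$ in the level aspect. It holds when $\log P/\log q$ stays in a compact part of an explicit open set whose complement in $(0,\infty)$ has measure zero.
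\end{abstract}
\maketitle

\section{Introduction}

Kumar, Munshi and Singh \cite{KMS} broke the convexity bound for $GL(3)\times GL(2)$ $L$-functions when the two forms have prime levels $P$ and $q$ with $q^{1/2+\eps}<P<q^{3/2-\eps}$. Their theorem leaves two questions. Can the $GL(2)$ form carry only a tiny share of the conductor? And can the level aspect be treated for $GL(n)\times GL(2)$ with $n>3$? We answer both in the affirmative, for almost every relative size of the levels.

Let $\mathcal K_n$ be the set of $\kappa>0$ for which there are positive integers $a,b$ with
\begin{equation}\label{window}
a\ \text{even},\qquad 2b\ge na+4,\qquad 0<ab\Big(\kappa+\frac n2\Big)-b^2<\frac1{10}.
\end{equation}

\begin{theorem}\label{main}
Let $n\ge2$. The set $\mathcal K_n$ is open, and its complement in $(0,\infty)$ has Lebesgue measure zero. For each compact $\mathcal K\subset\mathcal K_n$ there is $\delta=\delta(n,\mathcal K)>0$ with the following property.

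Let $\pi$ be a unitary cuspidal automorphic representation of $GL(n,\A_\Q)$ of conductor $P$. Let $f$ be a holomorphic or Maass newform of prime level $q\nmid P$ with trivial nebentypus. Let $\mathcal Q=P^2q^n$ be the arithmetic conductor of $\pi\times f$. If $P=q^\kappa$ with $\kappa\in\mathcal K$, then
\[
L(1/2,\pi\times f)\ll \mathcal Q^{1/4-\delta}.
\]
The implied constant depends only on $n$, $\mathcal K$ and a bound for the archimedean parameters of $\pi$ and $f$.
\end{theorem}

The convexity bound is $\mathcal Q^{1/4+\eps}$. Since $\mathcal K_n$ is unbounded, $q$ may be an arbitrarily small power of $\mathcal Q$. The level $P$ may be prime. We assume nothing about the ramified components or the central character of $\pi$, and we do not assume the Ramanujan conjecture. For $n=3$ the theorem enlarges the range $1/2<\kappa<3/2$ of \cite{KMS} to almost all $\kappa>0$. For general $\pi$ with $n\ge4$ we know of no earlier subconvex bound in this setting, in any range.

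Every positive rational number is the left endpoint of an interval inside $\mathcal K_n$. For instance, $a=2$ and $b=2k+n$ give
\[
k<\kappa<k+\frac1{20(2k+n)}\qquad(k=1,2,\dots).
\]
The theorem has limits. The integers themselves are not in $\mathcal K_n$, so the case $P\asymp q$ is not covered. Nor is the case in which one form is fixed. The saving $\delta$ is effective but very small, and for $n=3$ it is much weaker than that of \cite{KMS} where both apply.

For $GL(2)$ and $GL(2)\times GL(2)$ the level aspect was developed by Duke, Friedlander and Iwaniec \cite{DFI}, by Kowalski, Michel and VanderKam \cite{KMV}, and by Michel and Venkatesh \cite{MV}. Triple products are treated in \cite{HMN}. Holowinsky and Munshi \cite{HM} showed that a second varying level can help. In degree six, Munshi has treated a fixed $GL(3)$ form against $GL(2)$ forms of conductor $p^j$ with $j\ge2$. See the account by Mitra \cite{Mit}, who proves subconvexity for certain symmetric squares of forms of level $p^2$. In unbounded rank there are the works of Nelson \cite{Nel}, Yang \cite{Yang}, Marshall \cite{Mar}, and Hu and Nelson \cite{HN1,HN2}. These concern archimedean aspects, or finite places where the ramification is deep.

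We do not use the delta symbol. We write a high power of the $L$-value as a period of an Eisenstein wave packet, an idea that appears in \cite{MV,Nel,HN2}. Here the packet lives on $GL(2b)$, and $b$ is chosen according to $\kappa$. The saving comes from groups generated by transvections modulo $q$. The dichotomy we use for such groups is in the spirit of McLaughlin \cite{McL}, and one case is excluded by an argument of Taussky and Zassenhaus \cite{TZ}. The vectors at our auxiliary prime are variants of Howe vectors and of the microlocalized vectors in \cite{Mar,HN1}.

\section{The Set-up}

Write $G_m=GL(m)$, and let $U_m$ be the upper unipotent group. Let $e_1,\dots,e_m$ be the standard row vectors and $\cP_m$ the stabilizer of $e_m$. The standard character $\psi$ of $\A/\Q$ is extended to $U_m$ by $\psi(u)=\psi(\sum u_{i,i+1})$. The letter $\ell$ denotes a place, and $K_\ell$ is the standard maximal compact subgroup. At finite places, integral points have volume one. Let $\sigma$ be the representation generated by $f$, so that $\sigma_q$ is an unramified twist of the Steinberg representation. All $L$-functions are finite parts, and a superscript lists omitted primes. Put
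\[
N=\mathcal Q^{1/2}=Pq^{n/2}.
\]

\subsection{Standard facts}
We use the following results.
\begin{enumerate}
\item[(F1)] The local exponents of $\pi$ have real part at most $\frac12-\frac1{n^2+1}$ in absolute value \cite{LRS,MS}. For $\sigma$ the bound is $7/64$ \cite{Kim}.
\item[(F2)] Both $L(1+\eps,\pi\times\tilde\pi)$ and $L(1+\eps,f\times f)$ are $O(\mathcal Q^\eps)$ \cite{Li}. Hence, for $0\le\re s\le1$ and up to a power of $1+|s|$,
\[
L(s,\pi\times f)\ll N^{1-\re s+\eps},\qquad (s-1)L(s,f\times f)\ll q^{1-\re s+\eps}.
\]
\item[(F3)] For an irreducible unitary generic local representation, restriction of Whittaker functions to $\cP_m$ is injective. The image contains $C_c^\infty(U_m\backslash\cP_m,\psi)$, and the $L^2(U_m\backslash\cP_m)$-norm is $G_m$-invariant \cite{Ber,Bar,J2}. We call it the Kirillov norm.
\item[(F4)] For unitary generic inducing data, the Jacquet integral is an isometry from the induced norm to the Kirillov norm, up to a constant depending only on measures \cite[Appendix A]{FLO}. At a prime $\ell$ this constant is $1+O(1/\ell)$, as one sees on spherical vectors.
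\item[(F5)] The archimedean Jacquet integral $W(g)$ of a $K_\infty$-finite flat section is entire in the inducing parameters. In vertical strips it is bounded by a power of $\|g\|$ times a polynomial in the parameters, and it decays rapidly as a simple root tends to infinity \cite{J1}.
\end{enumerate}

\subsection{Choice of parameters}
By compactness we may fix $a,b$ as in \eqref{window} and $x_0>0$ such that $x=ab(\kappa+n/2)-b^2$ lies in $[x_0,1/10]$. Put
\begin{equation}\label{R}
r=na,\qquad d=2b\ge r+4,\qquad R^2=N^aq^{-b},\qquad\text{so that }R^d=q^x .
\end{equation}
We write $G=G_d$, $U=U_d$, $\cP=\cP_d$, and assume that $q$ is large. Choose a prime $p\nmid P$ with $q^\eta\le p\le2q^\eta$, and put $T=q^{\eta'}$. Here $\eta>0$ is small in terms of $d$ and $x_0$, and $\eta'>0$ is small in terms of $\eta$. Exponents $O(1)$ on $p$, $q$ and $T$ depend only on $d$. The value of $\eps$ may change from line to line, and
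\[
A\preceq B\quad\text{means}\quad A\ll q^\eps T^{O(1)}B .
\]

Let $z_1,\dots,z_a$ be small, distinct, purely imaginary numbers. Let $\tau$ be the representation of $G_r(\A)$ induced from $\bigotimes_i\tilde\pi|\cdot|^{-z_i}$. It is unitary and generic, and it has conductor $P^a$. It is realized by Eisenstein series whose Whittaker coefficient does not vanish identically \cite{Sha}. All estimates will be uniform in $z$, and at the end we let $z\to0$.

\subsection{Fourier expansion}
Let $\phi$ be smooth on $\cP_m(\Q)\backslash G_m(\A)$. For $1\le l\le m$, let $U_{m,l}$ be the unipotent radical of type $(m-l,1,\dots,1)$, and put
\[
\phi_l(g)=\int_{U_{m,l}(\Q)\backslash U_{m,l}(\A)}\phi(ug)\,\overline\psi\Big(\sum_{i>m-l}u_{i,i+1}\Big)\,du .
\]
This is the $G_l$-Whittaker coefficient of the constant term of type $(m-l,l)$. Expanding along the columns, from right to left, writes $\phi$ as a sum of $\cP_m(\Q)$-translates of the $\phi_l$. Parseval's identity at each step gives the following lemma.

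\begin{lemma}\label{parseval}
If $w(g)\ge0$ depends only on $e_mg$ and $|\det g|$, then
\[
\int_{\cP_m(\Q)\backslash G_m(\A)}|\phi|^2w=\sum_{l=1}^m\int_{G_{m-l}(\Q)U_{m,l}(\A)\backslash G_m(\A)}|\phi_l|^2w .
\]
\end{lemma}

\subsection{Ideas behind the proof}
This subsection is only a sketch. The number $L(1/2,\pi\times f)^{ab}$ is a pairing of two functions. The first is an Eisenstein series $\phi$ on $G$, induced from $b$ copies of $f$. We view it as a function on lattices of covolume $R^{-d}$, with values in a representation of $G(\F_q)$. The second is a Fourier series $F$ formed with the coefficients of $\tau$. It depends on a lattice and on a lattice vector $v$ of length about one. There are about $R^d$ such vectors, and Cauchy's inequality gives exactly the convexity bound.

The automorphy of $\tau$ and Poisson summation show that $F$ is a sum of vectors fixed by transvections $1+t\xi v$. Here $\xi$ runs over about $R^d$ short dual vectors. Thus we want $R^d$ large, so that there are many $v$. We also want $R^d$ small compared with $q$, so that being fixed is a real constraint. Now $R^d=N^{ab}q^{-b^2}$, where the quadratic exponent comes from the level of $f$. This is why both demands can be met, and it is the origin of \eqref{window}.

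If $\phi$ correlates with $F$ for many $v$, then part of $\phi$ is fixed by a large group generated by transvections. Such a group may contain all the transvections belonging to one short $\xi$. Rankin--Selberg theory shows that this is rare. Otherwise the group is of symplectic type, and the test vector at $p$ excludes this.

\section{Test Vectors}

At each place we define functions $W^\flat_\ell$ and $W'_\ell$ on $G(\Q_\ell)$ that transform by $\psi$ under $U$. They are equal unless $\ell=q$. Let $\cH$ be the group generated by $U$ and the matrices $\diag(h,1_{d-r})$ with $h\in G_r$.

\subsection{The prime $q$}
For $m=2j$ put
\[
J_m=\{k\in G_m(\Z_q):q\mid k_{ii'}\text{ for $i$ odd and $i'$ even}\},\qquad
\bt_m=\diag\big(q^{\lfloor i/2\rfloor-j}\big)_{1\le i\le m}.
\]
Then $|\det\bt_m|=q^{j^2}$, and $\psi$ is trivial on $U_m\cap\bt_mJ_m\bt_m^{-1}$. We call $U_m\bt_mJ_m$ \emph{the cell}. By the \emph{mass} of $W$ we mean the measure $|W(g)|^21_{\Z_q^m}(e_mg)|\det g|\,dg$ on $U_m\backslash G_m$. Let $W^\flat$ be the $J_m$-invariant function that transforms by $\psi$, is supported on the cell, is positive at $\bt_m$, and has mass one.

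\begin{lemma}\label{atq}
Let $\rho_1,\dots,\rho_j$ all equal $\sigma_q$, and put $\beta=1$. Alternatively, let them be unitary generic unramified representations of $G_2(\Q_q)$ that obey the first bound in \textup{(F1)}, and put $\beta=2/(n^2+1)$.

The representation induced from $\bigotimes\rho_i|\cdot|^{s_i}$ has a $J_m$-fixed flat section $\bff_q$ of norm one whose Jacquet integral satisfies
\[
W_s=c\,q^{\sum(2i-1)s_i}\,\Theta(s)\,W^\flat\quad\text{on the cell.}
\]
Here $c$ is independent of $s$, and $|c|=1+O(q^{-\beta})$. The function $\Theta$ is a Laurent polynomial of bounded degree in the $q^{s_i-s_{i'}}$, and the coefficients of $\Theta-1$ are $O(q^{-\beta/2})$. For imaginary $s$, the mass of $W_s$ outside the cell is $O(q^{-\beta/2})$.
\end{lemma}

\begin{proof}
Let $Q$ be the upper parabolic subgroup of type $(2,\dots,2)$, with radical $V$. Let $w\in J_m$ be the permutation that reverses the order of the blocks. Put $\upsilon=\vol(V\cap J_m)$. Let $W_i$ be the right translate by $\diag(q,1)$ of the normalized newvector of $\rho_i$. It is $J_2$-fixed, $W_i(\bt_2)=1$, and its Kirillov norm is $1+O(q^{-\beta})$.

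Let $\bff$ be the $J_m$-fixed section supported on $QJ_m$ with $\bff(1)=\bigotimes W_i$. Counting points modulo $q$ gives $\|\bff\|^2=\upsilon(1+O(q^{-\beta}))$. In the Jacquet integral $\int_V\bff_s(wu\bt_m)(1)\overline\psi(u)\,du$ we conjugate $u$ by $\bt_m$. Up to a constant of modulus one, the result is
\[
\delta_Q^{1/2}(\bt_m)\,\upsilon\,q^{\sum(2i-1)s_i}\,\Theta(s),
\]
which defines $\Theta$. This is a value of an Iwahori-fixed Whittaker function of an unramified principal series. The recursion for all such values in \cite{BBBG} shows that $\Theta$ is a Laurent polynomial whose degree is bounded in terms of $m$.

The integrand depends on $s$ through the norms of the exterior products of the first $2i$ rows of $u$. These norms all equal one only when $u$ is integral. An integral $u$ with $wu\in QJ_m$ lies in $J_m$, by uniqueness of the block $LU$ decomposition modulo $q$. So the constant term of $\Theta$ is $1$.

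We have $\vol J_m=q^{-j^2}(1+O(1/q))$ and $\vol(U_m\cap J_m)=q^{-j}\upsilon$. The modulus character of the Borel subgroup at $\bt_m$ is $q^j\delta_Q(\bt_m)$. Therefore the cell has volume $\delta_Q^{-1}(\bt_m)\upsilon^{-1}q^{-j^2}(1+O(1/q))$ modulo $U_m$. For $\bff_q=\bff/\|\bff\|$ and imaginary $s$, the mass on the cell is thus $|\Theta(s)|^2(1+O(q^{-\beta}))$.

By (F3) and (F4) the total mass is $1+O(1/q)$. Hence $|\Theta|^2\le1+O(q^{-\beta})$ for imaginary $s$. By Parseval, every nonconstant coefficient of $\Theta$ is $O(q^{-\beta/2})$. The last assertion follows.
\end{proof}

When all $\rho_i=\sigma_q$, the $J_m$-fixed vector is unique up to a scalar. Indeed, any other double coset in $Q\backslash G_m/J_m$ would require a $G_2(\Z_q)$-fixed vector in $\sigma_q$.

Let $W_q^\flat$ be $W^\flat$ for $m=d$. Since $r$ is even, $\tau_q$ is induced from $r/2$ representations of the second kind \cite{Tad}. Let $W_\tau$ be the function that Lemma \ref{atq} provides at $s=0$. Define $W'_q$ to be right $J_d$-invariant and supported on $\cH\bt_dJ_d$, with
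\begin{equation}\label{Wq}
W_q'(\diag(h,1)\bt_d)=c'\,|\det h|^{\frac{d-r}2}\,W_\tau(h\bt_r)\,1_{\Z_q^r}(e_rh\bt_r).
\end{equation}
This is well defined. The entries $r$ and $r+1$ of $\bt_d$ agree, so the indicator function ensures invariance under $\cH\cap\bt_dJ_d\bt_d^{-1}$. Choose $c'$ so that $W'_q=W_q^\flat$ on the cell. The measure on $U\backslash\cH\bt_dJ_d$ is a multiple of $|\det h|^{r-d}dh$. So Lemma \ref{atq} shows that
\begin{equation}\label{diff}
W_q'-W_q^\flat\ \text{ has mass }\ O(q^{-1/(n^2+1)}).
\end{equation}
We also note that a $J_m$-invariant Whittaker function has mass only where $|\det g|\le q^{O(1)}$.

\subsection{The prime $p$}
Let $K^1=1+pM_m(\Z_p)$. Let $X$ be the matrix with ones just below the diagonal and zeros elsewhere. Its centralizer $\mathcal Z$ in $K_p$ consists of lower triangular matrices. It normalizes the character $\chi(k)=\psi(p^{-2}\operatorname{tr}Xk)$ of $K^1$. Put $\ba_m=\diag(p^{-2(m-i)})_{1\le i\le m}$, and define, with the probability measure on $K^1$,
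\[
(\mu W)(g)=\int_{K^1}\overline\chi(k)\,W(gk\ba_m^{-1})\,dk .
\]

\begin{lemma}\label{atp}
Let $W^\circ$ be any spherical Whittaker function with $W^\circ(1)=1$, and let $W=\mu W^\circ$. Then $W(gkz)=\chi(k)W(g)$ for $k\in K^1$ and $z\in\mathcal Z$. Moreover $W(\ba_m)=1$, and $W|_{\cP_m}$ is supported on $U_m\ba_m(K^1\cap\cP_m)$.
\end{lemma}

\begin{proof}
Conjugation by $\ba_m$ keeps lower triangular integral matrices integral. Also $\psi(\ba_mu\ba_m^{-1})=\chi(u)$ on $U_m\cap K^1$. The first two claims follow, using the Iwahori factorization of $K^1$.

Suppose $W(\diag(h,1))\ne0$. Equivariance under the last column of $K^1\cap U_m$ forces $p^2e_{m-1}h\in e_{m-1}+p\Z_p^{m-1}$. Thus $p^2h\in\cP_{m-1}K^1$. Repeating this argument in each smaller size gives the last claim.
\end{proof}

For $m=d$, let $W_p^\flat$ equal $W$ where $e_dg\in\Z_p^{d-1}\times\Z_p^\times=e_d\mathcal Z$, and let it vanish elsewhere. It is independent of $W^\circ$ and is supported on $U\ba_dK^1\mathcal Z$. Put
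\[
\Delta=|\det\ba_d|=p^{d(d-1)},\qquad \nu=\int_{U\backslash G}|W_p^\flat|^2|\det g|\,dg\ \gg p^{-O(1)}.
\]
By (F3), $\|\mu W^\circ\|^2\ll\nu\|W^\circ\|^2$ in every unitary generic unramified representation.

\subsection{The other primes}
Let $\ell\ne p,q$ be prime, and let $\alpha$ be the tuple of inverse roots of $L(s,\tau_\ell)$. Let $W^\flat_\ell$ be right $K_\ell$-invariant. At $\ell^\lambda=\diag(\ell^{\lambda_i})$, give it the value $\delta^{1/2}(\ell^\lambda)s_\lambda(\alpha)$ if $\lambda_1\ge\dots\ge\lambda_d\ge0$, and zero otherwise. Here $\delta$ is the modulus character of the Borel subgroup and $s_\lambda$ is the Schur polynomial. The value vanishes unless $\lambda_{r+1}=0$. So the support lies in $\cH K_\ell$.

\subsection{The real place}
For a Schwartz function on row vectors we write $\Phi(w)=\int\hat\Phi(y)\psi(wy)\,dy$. Let $\mathcal S$ be the span of the functions $W(h)\Phi(e_rh)$ on $G_r(\R)$, where $W$ is a $K_\infty$-finite Whittaker function of $\tau_\infty$ and $\hat\Phi$ is supported in the unit ball.

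We want an element of $\mathcal S$ that decays quickly as $\det h\to0$. Let $\Delta_j$ denote any $j\times j$ minor of the last $j$ rows of $h$, with $\Delta_0=1$. Multiplication by each $\Delta_1$ preserves $\mathcal S$. Given $\Delta_{j+1}$ and $\Delta_{j-1}$, Cramer's rule supplies a column $\xi$ and a row $v$, with entries $0$ or $\pm\Delta_j$, such that
\begin{itemize}
\item $\xi$ is killed by the last $j$ rows of $h$, and $e_{r-j}h\xi=\Delta_{j+1}$;
\item $v$ is a combination of the last $j$ rows, in which $e_{r-j+1}h$ has coefficient $\Delta_{j-1}$.
\end{itemize}
Then $h\xi vh^{-1}$ is strictly upper triangular. So the right derivative of $W$ at $h$ in the direction $\xi v$ is a nonzero constant times $\Delta_{j+1}\Delta_{j-1}W(h)$. It follows that if every $A\Delta_j$ preserves $\mathcal S$, then so does every $A^2\Delta_{j-1}\Delta_{j+1}$. By induction, $A\cdot\det$ preserves $\mathcal S$ for some product $A$ of minors.

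Multiply a nonzero $W\Phi$ by a large power of $A\cdot\det$, and call the result $\mathcal W\in\mathcal S$. Let $\mathcal L$ be the group of lower triangular matrices whose first $r$ rows are those of the identity. The product map $\cH\times\mathcal L\to G$ is an open embedding. For $\varrho\in C_c^\infty(\mathcal L)$ supported near $1$, put
\[
W_\infty^\flat(\diag(h,1)\lambda)=|\det h|^{\frac{d-r}2}\mathcal W(h)\varrho(\lambda)\qquad(\lambda\in\mathcal L),
\]
and extend by zero outside $\cH\mathcal L$.

Let $\bff_\infty$ be a $K_\infty$-finite flat section of the representation induced from $\bigotimes_{j\le b}\sigma_\infty|\cdot|^{s_j}$. Let $W_{\infty,s}$ be its Jacquet integral, and put
\[
Z(s)=\int_{U\backslash G(\R)}W_{\infty,s}\,\overline{W^\flat_\infty}\,|\det g|^{1/2}dg .
\]
By (F5) and the power of $\det$, this is holomorphic and polynomially bounded for $|\re s_j|\le2$. We can arrange that $Z$ is not identically zero. Indeed, take $s=0$. By (F3), the integral over $h$ at $\lambda=1$ is a nonzero continuous functional of the section. So it is nonzero on some $K_\infty$-finite section, and we let $\varrho$ approximate the delta function.

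Let $\omega$ be harmonic measure for the strip $0<\re s<3/4$, seen from $1/2$ and restricted to the line $\re s=3/4$. We regard it as a measure on $\R$, of mass $2/3$. The zeros of an analytic function form a null set. So there is a compact $\mathcal E\subset\R^b$ with $\omega^{\otimes b}(\mathcal E)\ge\frac12(2/3)^b$ such that
\begin{equation}\label{nonzero}
\Big|Z(s)\prod_{i<j}(s_i-s_j)\Big|\gg1\qquad\text{for } s_j=\tfrac14+it_j,\ t\in\mathcal E .
\end{equation}
We make these choices at $z=0$, using flat sections for $\tau_\infty$ as well. They then serve for all nearby $(\pi_\infty,\sigma_\infty,z)$. The pairs $(\pi_\infty,\sigma_\infty)$ with bounded parameters that obey (F1) form a compact set. Hence finitely many choices suffice, and all estimates below are uniform.

\subsection{A common property}
For a column $y$ of length $r$, let $y^+$ be the column $(y,1,0,\dots,0)$ of length $d$.

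\begin{lemma}\label{local}
There are numbers $C_\ell$, almost all equal to $1$, with $\prod_\ell C_\ell\ll R^2$ and the following property. For every $g\in G(\Q_\ell)$, the function
\[
h\mapsto|\det h|^{-\frac{d-r}2}\,W'_\ell(\diag(h,1)g)
\]
is a finite sum of terms $W(h)\Phi(e_rh)$. Here $W$ is in the Whittaker model of $\tau_\ell$, and $\hat\Phi(y)=0$ unless $\|g^{-1}y^+\|_\ell\le C_\ell$.

For $\ell=p$ we also have $\Phi(0)=0$, and $m\mapsto W(mh)$ has compact support on $U_r\backslash\cP_r$ whenever $\Phi(e_rh)\ne0$.
\end{lemma}

\begin{proof}
Multiplying $g$ on the left by an element of $\cH$ changes the frequencies $y$ by an affine map, and leaves $g^{-1}y^+$ unchanged. So it suffices to treat representatives for the support modulo $\cH$.

At $\infty$ the claim holds by construction, with $C_\infty\ll1$. At $q$ it follows from \eqref{Wq}. The frequencies lie in $\bt_r\Z_q^r$, which gives $C_q=q^{r/2-b}$.

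At $p$, take $g\in\ba_dK^1\mathcal Z$. The function is a multiple of
\[
(\mu W_\tau^\circ)(h\ba_r)\,1_{e_r+p\Z_p^r}(e_rh\ba_r).
\]
Indeed, as functions of $h\ba_r$ both have the same equivariance, and both are supported on $U_r\ba_rK^1$ by the proof of Lemma \ref{atp}. The frequencies lie in $p^{-1}\ba_r\Z_p^r$, so we may take $C_p=1$. The compactness claim follows from Lemma \ref{atp}.

At any other prime take $g\in K_\ell$, and let $\ell^c$ be the conductor of $\tau_\ell$. If $c=0$, the function is $W_\tau^\circ(h)1_{\Z_\ell^r}(e_rh)$. If $c>0$, the formula for the newvector on the torus \cite{Mat} shows that it is
\[
\sum_wW_\tau^{\rm new}(hk_w^{-1})\,1_{w+\ell^c\Z_\ell^r}(e_rh).
\]
Here $w$ runs over primitive rows modulo $\ell^c$, and $k_w\in G_r(\Z_\ell)$ has last row $w$. So $C_\ell=\ell^c$. Finally, $P^aq^{r/2-b}=R^2$.
\end{proof}

\section{Cauchy and Poisson}

\subsection{The period}
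Let $E(s)$ be the Eisenstein series on $G(\A)$ induced from $\bigotimes_{j\le b}\sigma|\cdot|^{s_j}$. We use the sections $\bff_\infty$ and $\bff_q$, and spherical sections elsewhere. The inducing cusp forms are normalized through their Whittaker functions, so their $L^2$-norms are $O(q^\eps)$. Write $s_{ij}=s_i-s_j$. The Whittaker coefficient of $E(s)$ is \cite{Sha}
\begin{equation}\label{whit}
\prod_{i<j}L^{(q)}(1+s_{ij},f\times f)^{-1}\cdot W_{\infty,s}\,W_{q,s}\prod_{\ell\ne q,\infty}W^\circ_{\ell,s}.
\end{equation}

Fix $t\in\mathcal E$ and put $s_j^0=\frac14+it_j$. With $u=s-s^0$, define
\begin{align*}
H(s)&=\prod_je^{u_j^2}\,\frac{T^{u_j}-T^{-u_j}}{2\pi i\,u_j},\\
A(s)&=H(s)\,R^{2\sum s_j}\prod_{i<j}s_{ij}\,q^{s_{ij}}L^{(q)}(1+s_{ij},f\times f),\\
\phi^0&=\int_{(i\R)^b}A(s)E(s)\,ds,\qquad\phi=\mu\phi^0 .
\end{align*}
Let $W^\flat=\prod W_\ell^\flat$ and $W'=\prod W'_\ell$. Put
\[
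F(g)=\sum_{\gamma\in U(\Q)\backslash\cP(\Q)}W^\flat(\gamma g),\qquad F'(g)=\sum_{\gamma\in U(\Q)\backslash\cP(\Q)}W'(\gamma g).
\]
These series converge absolutely, because $W^\flat$ and $W'$ obey the usual gauge estimates.

Write $\|F\|^2$ for the integral of $|F|^2|\det|^{1+2\eps}$ over $\cP(\Q)\backslash G(\A)$. Only the term $l=d$ occurs in Lemma \ref{parseval}, so this is an Euler product. At a prime $\ell\ne p,q$ the factor is $\prod_{i,j}(1-\alpha_i\bar\alpha_j\ell^{-1-2\eps})^{-1}$. From (F1), (F2) and \eqref{diff} we get
\begin{equation}\label{normF}
\|F'\|^2\preceq\nu,\qquad\|F-F'\|^2\preceq\nu q^{-1/(n^2+1)}.
\end{equation}
The period that we study is
\[
I=\int_{\cP(\Q)\backslash G(\A)}\phi\,\overline F\,|\det g|^{1/2}dg .
\]
It converges absolutely by \eqref{normF} and the estimates of Sections \ref{int} and \ref{lat}.

\begin{lemma}\label{period}
There are $c\asymp1$ and $\theta=\theta(d)>0$ such that
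\[
|I|=c\,\nu\Delta^{-1/2}q^{-b^2/2}\,\big|\mathcal G(s^0)+O(q^\eps T^{-\theta}N^{ab/2})\big|,
\]
where
\[
\mathcal G(s)=\Theta(s)Z(s)\prod_{i<j}s_{ij}\ \prod_{j\le b}\prod_{i\le a}N^{s_j}L^{(pq)}\big(\tfrac12+s_j+z_i,\pi\times f\big).
\]
\end{lemma}

\begin{proof}
Unfold $I$ to $U(\A)\backslash G(\A)$. Adding the same number to all $s_j$ multiplies $E(s)$ by a power of $|\det|$. So we may move to $\re s_j=1$, where everything converges absolutely, and insert \eqref{whit}.

At a prime $\ell\ne p,q$, Cauchy's identity for Schur polynomials gives the local $L$-factor. The prime $p$ gives $\nu\Delta^{-1/2}$. By Lemma \ref{atq}, the prime $q$ gives a constant of size one times $q^{-b^2/2}q^{\sum(2j-1)s_j}\Theta(s)$. Moreover
\[
R^{2\sum s_j}\,q^{\sum(2j-1)s_j}\prod_{i<j}q^{s_{ij}}=N^{a\sum s_j}.
\]
We are left with $\int H(s)\mathcal G(s)\,ds$.

For small $\theta$, consider the tube $|\re s_j-\frac14|\le\theta$. There $\Theta=1+o(1)$, and by (F1) the Euler factors at $p$ and $q$ are $1+o(1)$. So (F2) gives $\mathcal G(s)\ll q^\eps N^{ab/2}$ in the tube, up to a polynomial in $s$. In each variable, move the term $T^{-u_j}$ to $\re u_j=\theta$ and the term $T^{u_j}$ to $\re u_j=-\theta$. The iterated residue is $\mathcal G(s^0)$, and every other term carries a factor $T^{-\theta}$.
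\end{proof}

\subsection{Poisson}
We have $G(\Q)\backslash G(\A)=G(\Z)\backslash\big(G(\R)\times\prod_{\ell<\infty}K_\ell\big)$. Fix $\mathbf x=(g,(k_\ell)_{\ell\ne q})$, and regard
\[
\phi_{\mathbf x}:k_q\mapsto\phi(\mathbf xk_q)
\]
as a vector in $L^2(G(\F_q))$. The group $G(\F_q)$ acts on this space by left translation. For a nonzero rational row $v$, choose $\gamma_v\in G(\Q)$ with last row $v$. Let $F'_{\mathbf x,v}$ be the vector $k_q\mapsto F'(\gamma_v\mathbf xk_q)$. It vanishes unless $v$ is a primitive integer vector with $|vg|\le2$, and the same is true for $F$. Call this set of vectors $\mathcal V$.

Let $Y_0$ be a large constant multiple of $R^2$. Let $\Xi$ be the set of primitive integer columns $\xi$ with $|g^{-1}\xi|\le Y_0$. With $X'=k_pXk_p^{-1}$, put
\[
\Xi_v=\{\xi\in\Xi:\ v\xi=0,\ \ vX'\xi\equiv0\bmod p\}.
\]
For $\xi\in\Xi_v$, let $\Pi_{v,\xi}$ be the projection onto the vectors fixed by the \emph{root group}
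\[
U_{v,\xi}=\{1+t\xi v:t\in\F_q\}.
\]
For fixed $v$ these projections commute. Let
\[
B_v=1-\prod_{\xi\in\Xi_v}(1-\Pi_{v,\xi}),
\]
which projects onto the sum of their images. For an integer vector $v$ that is not primitive, put $\Xi_v=\emptyset$ and $B_v=0$.

\begin{lemma}\label{poisson}
For $v\in\mathcal V$ we have $B_vF'_{\mathbf x,v}=F'_{\mathbf x,v}$.
\end{lemma}

\begin{proof}
Write $F'(\mathbf y)=\sum_{\gamma\in\cH(\Q)\backslash\cP(\Q)}F_0(\gamma\mathbf y)$, where
\[
F_0(\mathbf y)=\sum_{\gamma\in U_r(\Q)\backslash G_r(\Q)}W'(\diag(\gamma,1)\mathbf y).
\]
By Lemma \ref{local}, $F_0(\mathbf y)$ is a finite sum of expressions
\[
\sum_{0\ne w\in\Q^r}\Phi(w)\sum_{\gamma\in U_r(\Q)\backslash\cP_r(\Q)}W(\gamma\gamma_w).
\]
Here $W$ is the Whittaker coefficient of an automorphic form $\varphi$ in $\tau$.

Suppose $\Phi(w)\ne0$. Then the $p$-component of $W(\,\cdot\,\gamma_w)$ has compact support on $U_r\backslash\cP_r$. Such vectors vanish in all derivatives of order less than $r$ \cite{BZ}. So the terms $\varphi_l$ with $l<r$ drop out of the Fourier expansion at $\gamma_w$, and the inner sum is $\varphi(\gamma_w)=\varphi(1)$.

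Since $\Phi(0)=0$, Poisson summation turns the expression into $\varphi(1)\sum_{y\in\Q^r}\hat\Phi(y)$. Thus
\begin{equation}\label{short}
F_0(\mathbf y)\ne0\quad\Longrightarrow\quad\prod_\ell\|\mathbf y_\ell^{-1}y^+\|_\ell\ll R^2\ \text{ for some }y\in\Q^r .
\end{equation}

Now consider one term $k_q\mapsto F_0(\mathbf y)$, with $\mathbf y=\gamma\gamma_v\mathbf xk_q$. Suppose that it is nonzero for some $k_q$. Take $y$ from \eqref{short}, and let $\xi$ be a primitive integer multiple of $(\gamma\gamma_v)^{-1}y^+$. The product formula gives $\xi\in\Xi$. The last two entries of $y^+$ vanish, and in particular $v\xi=0$.

At $p$ we have $\mathbf y_p\in\cH\ba_dk$ for some $k\in K^1\mathcal Z$. Then $e_dk=vk_p$, and the last two rows of $k$ kill $k_p^{-1}\xi$. Also
\[
e_{d-1}k=e_dXk\equiv e_dkX=vk_pX\pmod p .
\]
Hence $\xi\in\Xi_v$.

Finally, replace $k_q$ by $(1+t\xi v)k_q$. This multiplies $\mathbf y_q$ on the left by $1+t'y^+e_d$ for some $t'\in\Q_q$. All $G_r$-conjugates of this matrix lie in $U$, and $\psi$ is trivial on them because $r+1<d-1$. So the term is fixed by $U_{v,\xi}$.
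\end{proof}

\subsection{Cauchy's inequality}
Write $F=F'+(F-F')$. By Lemma \ref{poisson}, we may replace $\phi_{\mathbf x}$ by $B_v\phi_{\mathbf x}$ in the pairing with $F'_{\mathbf x,v}$. Cauchy's inequality and \eqref{normF} give
\begin{equation}\label{cauchy}
|I|^2\preceq\nu\int\Omega(\mathbf x)\,|\det g|^{-2\eps}\,d\mathbf x,
\end{equation}
where the integral is taken modulo $G(\Z)$ and
\[
\Omega(\mathbf x)=\sum_{v\in\mathcal V}\|B_v\phi_{\mathbf x}\|^2+q^{-1/(n^2+1)}\,|\mathcal V|\,\|\phi_{\mathbf x}\|^2 .
\]

\section{Bounding the integrals}\label{int}

Let $n_Y(g)$ be the number of nonzero integer columns $\xi$ with $|g^{-1}\xi|\le Y$. For primitive $\xi$, let $\Pi_\xi$ be the projection onto the vectors fixed by
\[
U_\xi=\{1+\xi w:\ w\in\F_q^d,\ w\xi=0\}.
\]

\begin{lemma}\label{eis}
Let $1\le Y\le q$, and put $\mathcal Y=(Y/R)^2+(Y/R)^d$. Then
\[
\int\|\phi^0_{\mathbf x}\|^2\preceq1,\qquad
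\int n_Y\|\phi^0_{\mathbf x}\|^2\preceq\mathcal Y,\qquad
\int\sum_{\substack{\xi\ \mathrm{primitive}\\|g^{-1}\xi|\le Y}}\|\Pi_\xi\phi^0_{\mathbf x}\|^2\preceq q^{-1/2}\mathcal Y .
\]
The same bounds hold for $(R^d|\det|)^c\phi^0$ with $|c|\le1$.
\end{lemma}

\begin{proof}
We use only that $H$ is entire, and that in fixed vertical strips it is bounded by $T^{O(1)}$ times a Gaussian. Multiplication by $(R^d|\det|)^c$ replaces $H(s)$ by $H(s_1-c,\dots,s_b-c)$, so the last assertion follows from the others. The first bound follows from (F2) and the Plancherel formula for Eisenstein series \cite{MW2}.

For the other two bounds, apply the involution $g\mapsto w_0\,{}^tg^{-1}w_0$, where $w_0$ is the antidiagonal permutation. It exchanges rows and columns, preserves $\sigma$ and $J_d$, and sends $s$ to $(-s_b,\dots,-s_1)$. The product over $i<j$ in $A(s)$ is unchanged. So we obtain a packet of the same shape, with $R^{-1}$ in place of $R$, and we must count rows. We keep the name $\phi^0$.

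Let $\Phi_Y$ be the indicator function of $\{|v|\le Y\}\times\widehat\Z^l$. By Lemma \ref{parseval} and the Iwasawa decomposition, the second integral is the sum over $l$ of
\begin{equation}\label{term}
\int_K\int_{G_{d-l}(\Q)\backslash G_{d-l}(\A)}\int_{U_l(\A)\backslash G_l(\A)}
\big|\delta_l^{-1/2}(m)\,\phi^0_l(mk)\big|^2\,\Phi_Y(e_lm_2)\,dm_2\,dm_1\,dk .
\end{equation}
Here $m=\diag(m_1,m_2)$, $K=\prod K_\ell$, and $\delta_l$ is the modulus character of type $(d-l,l)$.

For odd $l$ the constant term vanishes. For even $l$ it is a sum over subsets $S\subset\{1,\dots,b\}$ of size $l/2$ \cite{MW2}. To form the term $S$, one applies the intertwining operator that moves the blocks in $S$ to the end, and then takes the Eisenstein series on $G_{d-l}\times G_l$. In this term we shift all $s_j$ with $j\in S$ together to $\re s_j=\frac12+\eps$. The other variables stay imaginary. We claim that each pair $i<j$ then contributes $O(q^\eps)$, up to a polynomial in $s$. There are four cases.

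If $i,j\notin S$, this is (F2). If $i,j\in S$, the $L$-value in $A(s)$ cancels against the Whittaker coefficient on $G_l$, as in \eqref{whit}. If $i\notin S$ and $j\in S$, then $\re s_{ij}=-\frac12-\eps$, and $q^{s_{ij}}L^{(q)}(1+s_{ij},f\times f)\ll q^\eps$ by (F2).

If $i\in S$ and $j\notin S$, the two blocks are interchanged. With $u=s_{ij}$, the factor in $A(s)$ and the rank one intertwining operator combine to give
\begin{equation}\label{inter}
u\,q^u\,L^{(q)}(u,f\times f)\,M_q(u)\otimes M_\infty(u).
\end{equation}
The normalized local operators $M_\ell(u)L_\ell(1+u)\epsilon_\ell(u)/L_\ell(u)$ are holomorphic for $\re u\ge0$ and unitary for $\re u=0$. On each $K_\ell$-type they are rational in $u$ or in $\ell^{-u}$; see \cite{MW1,MS}. So \eqref{inter} is holomorphic and of polynomial growth for $0\le\re u\le\frac12+\eps$, which justifies the shift.

On the line $\re u=\frac12+\eps$, the integral defining $M_\infty$ converges absolutely by (F1), so $M_\infty$ is bounded. At $q$, the operator $M_q(u)L_q(1+u)/L_q(u)$ is holomorphic in $q^{-u}$ on the closed unit disc. The conductor of $\sigma_q\times\sigma_q$ is $q^2$, so this operator has norm $q^{-1}$ on the boundary. The maximum principle gives $\|M_q(u)\|\ll q^{-1}$ on our line. Hence \eqref{inter} is $O(q^{1/2}\cdot q^{1/2}\cdot q^{-1+\eps})$, and the claim is proved.

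We now estimate \eqref{term}. Use Plancherel in $m_1$ and Cauchy's inequality in the variables $s_j$ with $j\in S$. The integral over $m_2$ becomes a Rankin--Selberg integral
\[
\int|W(m_2)|^2\,\Phi_Y(e_lm_2)\,|\det m_2|^{1+2\eps}\,dm_2
\]
for a unitary representation induced from $l/2$ twists of $\sigma$. The primes other than $q$ contribute $O(q^\eps)$ by (F2). By scaling, the real place contributes $Y^{l(1+2\eps)}$ times its value at $Y=1$. That value is polynomially bounded in $s$: use (F4) at the exponent $1$, (F5) at a large exponent, and H\"older's inequality.

At $q$, the intertwined section is a multiple of $\bff_q$, by uniqueness. For the same reason, $m\mapsto\bff_q(mk)$ is a multiple of a $K_q$-translate of the product of the corresponding sections on $G_{d-l}$ and $G_l$. These multiples have mean square one over $k$. So by Lemma \ref{atq} the prime $q$ contributes $O(q^\eps)$.

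The power of $R$ in $A(s)$ contributes $R^{-l(1+2\eps)}$. Thus \eqref{term} is $\preceq(Y/R)^l$ for $2\le l\le d$, which proves the second bound.

For the third bound, the projection becomes the following operation at a point $\mathbf y$ for which $v=e_d\mathbf y_q$ is primitive. We average the right translates by $1+\zeta v$, over $\zeta\in\Z_q^d$ with $v\zeta=0$. This commutes with the Fourier expansion. It multiplies $\phi^0_l(\mathbf y)$ by the average of $\psi(e_{d-1}\mathbf y_q\zeta)$. That average vanishes unless the exterior product of the last two rows of $\mathbf y_q$ is integral. On the cell and its right $K_q$-translates this product has norm $q$. So only the mass outside the cell survives, and it is $O(q^{-1/2})$ by Lemma \ref{atq}.
\end{proof}

We pass from $\phi^0$ to $\phi=\mu\phi^0$. Write $d^*\mathbf x=|\det g|^{-1-2\eps}d\mathbf x$, and take $c=-\frac12-\eps$ above. We have $|\det|^c\phi=\Delta^c\mu(|\det|^c\phi^0)$. Plancherel and the bound $\|\mu W^\circ\|^2\ll\nu\|W^\circ\|^2$ give
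\begin{equation}\label{b1}
\int\|\phi_{\mathbf x}\|^2\,d^*\mathbf x\preceq\nu\Delta^{-1}R^d .
\end{equation}
The operator $\mu$ is an average of translations that change the lengths of vectors by factors $p^{O(1)}$. Therefore
\begin{align}
\int n_Y\|\phi_{\mathbf x}\|^2\,d^*\mathbf x&\preceq p^{O(1)}R^d\,\mathcal Y\qquad(1\le Y\le Y_0),\label{b2}\\
\int\sum_{\xi\in\Xi}\|\Pi_\xi\phi_{\mathbf x}\|^2\,d^*\mathbf x&\preceq p^{O(1)}R^{2d}q^{-1/2}.\label{b3}
\end{align}

\section{Transvections}

This section supplies the saving. Implied constants depend only on $d$.

\begin{lemma}\label{comm}
In any unitary representation of $G(\F_q)$, the projections onto the fixed vectors of two root groups have a commutator of norm $O(q^{-1/2})$.
\end{lemma}

\begin{proof}
Let the groups be $U_{v,\xi}$ and $U_{v',\xi'}$. If $v\xi'=v'\xi=0$ in $\F_q$, they commute.

If exactly one of these numbers is zero, they generate a Heisenberg group. In an irreducible representation with trivial central character the projections commute. In the others they have rank one, and their unit vectors have an inner product of modulus $q^{-1/2}$.

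Otherwise they are the two standard unipotent subgroups of a copy of $SL_2(\F_q)$. It suffices to consider a principal series, realized on $\mathbb P^1(\F_q)$ with a character $\chi_0$. The first fixed space is spanned by $\delta_\infty$ and the indicator function of $\F_q$. The second is spanned by $\delta_0$ and a bounded function equal to $\chi_0$ on $\F_q^\times$. For $\chi_0\ne1$, the normalized inner products between these bases are $O(q^{-1/2})$. For $\chi_0=1$ the same holds after the constants are removed.
\end{proof}

Put $D=4d^4$ and $d_1=d(d+1)/2$. Call integer rows $v_1,\dots,v_D$ \emph{generic} if any $d$ of them are independent modulo $q$, and no nonzero quadratic form modulo $p$ vanishes at $d_1$ of them.

\begin{lemma}\label{gen}
Let $v_1,\dots,v_D$ be generic, and let $\xi_i\in\Xi_{v_i}$. Assume that $|v_i\xi_j|\le q^{1/4}$ for all $i,j$. Then for some $l$, every element of $U_{\xi_l}$ is a product of $O(1)$ elements of the groups $U_{v_i,\xi_i}$.
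\end{lemma}

\begin{proof}
Put $a_{ij}=v_i\xi_j$. For each $j$, at most $d-1$ indices $i$ have $q\mid a_{ij}$. By Tur\'an's theorem there are at least $D/(2d-1)>dd_1$ indices among which $q\nmid a_{ij}$ for all $i\ne j$. Let $l$ be one of them, and let $\mathcal I$ be the set of the others. For distinct $i,j\in\mathcal I$ put
\[
c_i=-a_{il}/a_{li}\in\Q^\times,\qquad
\mathcal D_{ij}=a_{ij}a_{jl}a_{li}+a_{ji}a_{il}a_{lj}=-a_{li}a_{lj}(a_{ij}c_j+a_{ji}c_i).
\]
Join $i$ and $j$ if $\mathcal D_{ij}\ne0$. Since $|\mathcal D_{ij}|<q$, we then also have $q\nmid\mathcal D_{ij}$.

We first show that some vertex has at least $d-1$ neighbours. If not, there are $d_1$ indices with no edges among them. For these indices $v_i(c_j\xi_j)=-v_j(c_i\xi_i)$. Take $d$ of them, and define a rational matrix $S$ by $S\,{}^tv_j=c_j\xi_j$ for those $j$. Then $S$ is nonzero and antisymmetric. Pairing with the $d$ chosen rows shows that $S\,{}^tv_j=c_j\xi_j$ holds for all $d_1$ indices.

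Rescale $S$ to be a primitive integer matrix. As $\xi_j$ is primitive, $S\,{}^tv_j\in\Z\xi_j$. Hence $v_jX'S\,{}^tv_j\equiv0\bmod p$ for $d_1$ indices. By genericity, $X'S$ is antisymmetric modulo $p$, that is, $X'S\equiv S\,{}^tX'$. Then every $X'^mS$ is antisymmetric modulo $p$. The matrix $X'$ has a cyclic row vector $e$ modulo $p$, and
\[
(eX'^i)\,S\,{}^t(eX'^j)\equiv eX'^{i+j}S\,{}^te\equiv0\pmod p .
\]
So $p$ divides $S$, which is a contradiction.

Now let $j$ be a neighbour of $i$, and work in $\F_q$. Conjugate $U_{v_i,\xi_i}$ by $1+t\xi_jv_j$, where $t=-a_{il}/(a_{ij}a_{jl})$. We obtain $U_{w,\zeta}$ with
\[
w=v_i-\frac{a_{il}}{a_{jl}}v_j,\qquad\zeta=\xi_i+\frac{a_{il}a_{ji}}{a_{ij}a_{jl}}\xi_j .
\]
Here $w\xi_l=0$ and $v_l\zeta=\mathcal D_{ij}/(a_{ij}a_{jl})\ne0$. So the commutator of $1+t'\xi_lv_l$ and $1+\zeta w$ is $1+t'(v_l\zeta)\xi_lw$. These commutators fill out $U_{w,\xi_l}$. As $j$ runs over $d-1$ neighbours of $i$, the rows $w$ are independent. They therefore span the annihilator of $\xi_l$, and the groups $U_{w,\xi_l}$ have product $U_{\xi_l}$.
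\end{proof}

\begin{lemma}\label{prod}
Let $v_1,\dots,v_D$ be generic. Assume that $|\Xi|\le q^{1/8}$, and that $|v_i\xi|\le q^{1/4}$ for all $i$ and all $\xi\in\Xi$. Then every unit vector $\varphi$ satisfies
\[
|\langle B_{v_1}\cdots B_{v_D}\varphi,\varphi\rangle|\ll q^{-1/8}+\sum_{\xi\in\Xi}\|\Pi_\xi\varphi\|^2 .
\]
\end{lemma}

\begin{proof}
Put $M=|\Xi|$, and order $\Xi$. The projections
\[
\Pi'_{v,\xi}=\Pi_{v,\xi}\prod_{\xi'\in\Xi_v,\ \xi'<\xi}(1-\Pi_{v,\xi'})\qquad(\xi\in\Xi_v)
\]
are mutually orthogonal, and their sum is $B_v$. By Lemma \ref{comm}, each commutes with any $B_{v'}$ up to $O(M^2q^{-1/2})$. Each commutes with any root projection up to $O(Mq^{-1/2})$. The latter also holds for $\Pi_\zeta$ with $\zeta\in\Xi$, which is a product of $d-1$ root projections.

For $\boldsymbol\xi\in\prod\Xi_{v_i}$ put $\varphi_{\boldsymbol\xi}=\Pi'_{v_D,\xi_D}\cdots\Pi'_{v_1,\xi_1}\varphi$. The map $C\mapsto\sum_\xi\Pi'_{v,\xi}C\,\Pi'_{v,\xi}$ does not increase operator norms. If $C$ is a product of at most $D$ operators $B_{v'}$, it sends $C$ to $B_vC+O(M^3q^{-1/2})$. Summing over $\xi_D,\dots,\xi_1$ in turn, we get
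\begin{equation}\label{meas}
\sum_{\boldsymbol\xi}\|\varphi_{\boldsymbol\xi}\|^2=\langle B_{v_1}\cdots B_{v_D}\varphi,\varphi\rangle+O(M^3q^{-1/2}).
\end{equation}

The map $\varphi\mapsto(\Pi'_{v,\xi}\varphi)_\xi$ is a contraction into the direct sum. It commutes with a given root projection, or a given $\Pi_\zeta$, up to $O(M^{3/2}q^{-1/2})$. Move $\Pi_{v_i,\xi_i}$ past the factors with index greater than $i$, after which it acts trivially. Move $\Pi_\zeta$ past all the factors. This gives
\[
\sum_{\boldsymbol\xi}\|(1-\Pi_{v_i,\xi_i})\varphi_{\boldsymbol\xi}\|^2\ll\frac{M^3}q,\qquad
\sum_{\boldsymbol\xi}\|\Pi_\zeta\varphi_{\boldsymbol\xi}\|^2\ll\|\Pi_\zeta\varphi\|^2+\frac{M^3}q .
\]

An element of $U_{v_i,\xi_i}$ moves $\varphi_{\boldsymbol\xi}$ by at most $2\|(1-\Pi_{v_i,\xi_i})\varphi_{\boldsymbol\xi}\|$. Apply Lemma \ref{gen} and average over $U_{\xi_l}$. We find
\[
\|\varphi_{\boldsymbol\xi}\|^2\ll\sum_{\zeta\in\Xi}\|\Pi_\zeta\varphi_{\boldsymbol\xi}\|^2+\sum_i\|(1-\Pi_{v_i,\xi_i})\varphi_{\boldsymbol\xi}\|^2 .
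\]
Sum over $\boldsymbol\xi$ and use \eqref{meas}. The errors are $O(M^3q^{-1/2}+M^4q^{-1})=O(q^{-1/8})$.
\end{proof}

\section{The Sum over Lattice Vectors}\label{lat}

\begin{lemma}\label{omega}
For every $\mathbf x$,
\[
\Omega(\mathbf x)\ll|\det g|^{-1}\Big(\big(p^{-1/D}+n_p+q^{-1/8}n_{Y_0}\big)\|\phi_{\mathbf x}\|^2+p\sum_{\xi\in\Xi}\|\Pi_\xi\phi_{\mathbf x}\|^2\Big).
\]
\end{lemma}

\begin{proof}
Apply Poisson summation to a majorant of the ball whose Fourier transform is supported in the unit ball. This gives $|\mathcal V|\ll|\det g|^{-1}(1+n_1)$. For small $\eta$, this bounds the second term of $\Omega$. It also bounds the first term when $n_p\ge1$ or $n_{Y_0}>q^{1/8}$.

Suppose then that $n_p=0$ and $n_{Y_0}\le q^{1/8}$. By transference, all successive minima of $\Z^dg$ are $O(1/p)$. Using a reduced basis, enclose $\mathcal V$ in a box $\mathcal B$ of integer vectors whose sides have length at least $p$. We can do this with $|\mathcal B|\ll|\det g|^{-1}$ and with $|vg|\ll1$ on $\mathcal B$. For $v\in\mathcal B$ and $\xi\in\Xi$ we have $|v\xi|\ll R^2$, and so $|v\xi|\le q^{1/4}$.

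If a tuple in $\mathcal B^D$ is not generic, then one of $O(1)$ nonzero polynomials of bounded degree vanishes on it modulo $p$ or modulo $q$. These polynomials are the determinants of $d$ rows, and the determinants of the quadratic monomials of $d_1$ rows. Each coordinate falls in a given residue class with probability $O(1/p)$. So the proportion of non-generic tuples is $O(1/p)$.

Let $\overline B$ be the mean of $B_v$ over $\mathcal B$. Expanding $\overline B^D$ and using Lemma \ref{prod}, we get
\[
\langle\overline B^D\phi_{\mathbf x},\phi_{\mathbf x}\rangle\ll p^{-1}\|\phi_{\mathbf x}\|^2+\sum_{\xi\in\Xi}\|\Pi_\xi\phi_{\mathbf x}\|^2 .
\]
Since $\overline B\ge0$, we have $\overline B\le p^{-1/D}+p^{1-1/D}\overline B^D$. Finally,
\[
\sum_{v\in\mathcal V}\|B_v\phi_{\mathbf x}\|^2\le|\mathcal B|\,\langle\overline B\phi_{\mathbf x},\phi_{\mathbf x}\rangle ,
\]
and the lemma follows.
\end{proof}

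\section{Conclusion}

Insert Lemma \ref{omega} in \eqref{cauchy}, and use \eqref{b1}--\eqref{b3}. We obtain
\[
|I|^2\preceq\nu R^d\Big(\nu\Delta^{-1}p^{-1/D}+p^{O(1)}\big(R^{-2}+q^{-1/8}R^d\big)\Big).
\]
By \eqref{R}, $R^{-2}\le q^{-2x_0/d}$ and $q^{-1/8}R^d\le q^{-1/40}$. So the first term dominates once $\eta$ is small enough. Since $R^dq^{b^2}=N^{ab}$, Lemma \ref{period} gives
\[
\mathcal G(s^0)\ll q^\eps N^{ab/2}\big(T^{O(1)}p^{-1/(2D)}+T^{-\theta}\big)\ll N^{ab/2}q^{-\delta_1},
\]
for a suitable $\eta'$ and some $\delta_1=\delta_1(d,x_0)>0$.

Now let $z\to0$. Put $\Lambda(s)=e^{s^2}N^{s-1}L(s,\pi\times f)$. This function is entire, because $\pi$ is unramified at $q$ and $\sigma$ is not. Recall \eqref{nonzero}, and that $\Theta$ and the Euler factors at $p$ and $q$ are $1+o(1)$ at $s^0$. We get
\[
\prod_{j\le b}|\Lambda(\tfrac34+it_j)|^a\ll q^{-\delta_1}\qquad(t\in\mathcal E).
\]
By (F2), $|\Lambda|\le Cq^\eps$ in the strip $0\le\re s\le1$. So $\lambda(t)=\log\big(|\Lambda(\frac34+it)|/Cq^\eps\big)$ is nonpositive. Integrating $\sum_j\lambda(t_j)$ against $\omega^{\otimes b}$, and keeping only the set $\mathcal E$, gives
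\[
\int\lambda\,d\omega\le-\frac{\delta_1}{3ab}\log q+O(1).
\]
As $\log|\Lambda|$ is subharmonic, $\Lambda(1/2)\ll q^{\eps-\delta_1/(3ab)}$. Since $\mathcal Q=q^{2\kappa+n}$, this is the bound of Theorem \ref{main}.

It remains to describe $\mathcal K_n$, which is clearly open. Put $\alpha=2\kappa+n$. For almost every $\alpha$, the partial quotients of odd index are unbounded. Then infinitely many convergents $b/a'$ satisfy $0<\alpha-b/a'<1/(10a'b)$. With $a=2a'$, this is the last condition in \eqref{window}. Also $2b-na=4a'\kappa+o(1)$, which is at least $4$ for large $a'$. So almost every $\kappa>0$ lies in $\mathcal K_n$, and the proof is complete. \qed

\begin{thebibliography}{99}
\bibitem{Bar} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).
\bibitem{Ber} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$}, Lecture Notes in Math. 1041 (1984).
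\bibitem{BZ} J. Bernstein, A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup. 10 (1977).
\bibitem{BBBG} B. Brubaker, V. Buciumas, D. Bump, H. Gustafsson, \emph{Colored vertex models and Iwahori Whittaker functions}, arXiv:1906.04140.
\bibitem{DFI} W. Duke, J. Friedlander, H. Iwaniec, \emph{Bounds for automorphic $L$-functions II}, Invent. Math. 115 (1994).
\bibitem{FLO} B. Feigon, E. Lapid, O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
\bibitem{HM} R. Holowinsky, R. Munshi, \emph{Level aspect subconvexity for Rankin--Selberg $L$-functions}, arXiv:1203.1300.
\bibitem{HMN} Y. Hu, P. Michel, P. Nelson, \emph{The subconvexity problem for Rankin--Selberg and triple product $L$-functions}, arXiv:2207.14449.
\bibitem{HN1} Y. Hu, P. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.
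\bibitem{HN2} Y. Hu, P. Nelson, \emph{The subconvexity bound for standard $L$-function in level aspect}, arXiv:2503.12310.
\bibitem{J1} H. Jacquet, \emph{Integral representation of Whittaker functions}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem{J2} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem{Kim} H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$} (Appendix 2 by H. Kim and P. Sarnak), J. Amer. Math. Soc. 16 (2003).
\bibitem{KMV} E. Kowalski, P. Michel, J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).
\bibitem{KMS} S. Kumar, R. Munshi, S. K. Singh, \emph{Sub-convexity bound for $GL(3)\times GL(2)$ $L$-functions: Hybrid level aspect}, arXiv:2103.03552.
\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
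\bibitem{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66 (1999).
\bibitem{Mar} S. Marshall, \emph{Subconvexity for $L$-functions on $U(n)\times U(n+1)$ in the depth aspect}, arXiv:2309.16667.
\bibitem{Mat} N. Matringe, \emph{Essential Whittaker functions for $GL(n)$}, Doc. Math. 18 (2013).
\bibitem{McL} J. McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. 18 (1967).
\bibitem{MV} P. Michel, A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Mit} P. Mitra, \emph{The subconvexity problem for symmetric square $L$-functions in level aspect}, arXiv:2609.04155.
\bibitem{MW1} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).
\bibitem{MW2} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
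\bibitem{MS} W. M\"uller, B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14 (2004).
\bibitem{Nel} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem{Sha} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc., 2010.
\bibitem{Tad} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ec. Norm. Sup. 19 (1986).
\bibitem{TZ} O. Taussky, H. Zassenhaus, \emph{On the similarity transformation between a matrix and its transpose}, Pacific J. Math. 9 (1959).
\bibitem{Yang} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $GL(n+1)\times GL(n)$}, arXiv:2309.07534.
\end{thebibliography}
\end{document}
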